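# Sharpness of the phase transition for the vacant set of the lazy loop soup

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the loop soup of the lazy random walk on $\mathbb Z^d$, $d\ge3$, at intensity $\alpha$, and the set of sites that it visits at most $h$ times. For $h=0$ this is the vacant set. We show that there is no intermediate phase at intensities above $1/2$: connection probabilities decay exponentially above the critical intensity, and local uniqueness holds, without sprinkling, below it. The critical intensity exceeds $1/2$ when $d$ or $h$ is large, so in these cases the transition is sharp. The proof glues large clusters along hierarchical bridges, following Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira. The main new ingredient is a stochastic domination that trades all long loops for a slight increase in the intensity of short ones.

## 1. Introduction

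Sharpness of the phase transition is known for level sets of the Gaussian free field [9] and for the vacant set of random interlacements [10, 11]. Both proofs use that large-scale fluctuations average out. For instance, many interlacement trajectories cross a large box, so their number is concentrated.

The random walk loop soup lacks this feature. At every scale $L$, a box of side $L$ meets a number of order one of loops of size $L$, and the decoupling inequalities behind [9, 10, 11] fail. Alves and Sapozhnikov [1] found a weaker substitute and proved local uniqueness for the vacant set at small intensity. They left open whether it persists up to the critical point. To our knowledge, exponential decay up to the critical point was open as well. More is known about the clusters formed by the loops themselves [4, 5, 13]. There, long loops help connections and can often be discarded, whereas for the vacant set they are obstacles.

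We answer both questions for the lazy walk at intensities above $1/2$.

### 1.1. Main result

Let $P(x,x)=\frac12$ and $P(x,y)=\frac1{4d}$ for neighbours $x,y\in\mathbb Z^d$. A loop is a sequence $\gamma=(x_0,\dots,x_n)$ with $n\ge1$ and $x_n=x_0$. Its root is $x_0$ and its weight is
$$\mu(\gamma)=\frac1n\prod_{i=1}^nP(x_{i-1},x_i).$$
The loop soup at intensity $\alpha$ is the Poisson process with intensity $\alpha\mu$. Let $N^\alpha(x)$ be the total number of visits to $x$, counting the indices $1\le i\le n$ of each loop. Fix an integer $h\ge0$ and set
$$\mathcal V^\alpha=\{x:N^\alpha(x)\le h\},\qquad \alpha_*=\sup\{\alpha:\mathcal V^\alpha\text{ percolates}\}.$$
We call the sites of $\mathcal V^\alpha$ open. For $h=0$, $\mathcal V^\alpha$ is distributed as the vacant set of [1] with each site retained independently with probability $2^{-\alpha}$.

Write $N_L^\alpha$, $\mathcal V_L^\alpha$ and $\alpha_c(L)$ for the same objects when only loops of diameter at most $L$ are kept. With $B_n=[-n,n]^d\cap\mathbb Z^d$, define
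$$\begin{aligned}
\mathrm{Exist}(n)&=\{\mathcal V^\alpha\cap B_n\text{ has a cluster of diameter at least }n/5\},\\
\mathrm{Unique}(n)&=\{\text{all clusters of }\mathcal V^\alpha\cap B_n\text{ of diameter at least }n/10\text{ are connected in }\mathcal V^\alpha\cap B_{2n}\}.
\end{aligned}$$

**Theorem 1.1.** *Let $d\ge3$ and $h\ge0$. With constants $c,C\in(0,\infty)$ depending on $d,h,\alpha$, the following hold for all $n\ge1$.*

*i) If $\alpha>\max(\alpha_*,\frac12)$, then $\mathbb P[0\leftrightarrow\partial B_n\text{ in }\mathcal V^\alpha]\le e^{-cn}$.*

*ii) If $\frac12\le\alpha<\alpha_*$, then $\mathbb P[\mathrm{Exist}(n)\cap\mathrm{Unique}(n)]\ge1-Ce^{-n^c}$.*

*Moreover, if $\alpha_*>\frac12$, then $\alpha_c(L)\to\alpha_*$ as $L\to\infty$.*

**Proposition 1.2.** *One has $\alpha_*>\frac12$ if $d\ge d_0$ and $h\ge0$, and also if $d\ge3$ and $h\ge h_0(d)$.*

In these cases, then, the thresholds for percolation, for exponential decay and for local uniqueness coincide.

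The result falls short of the full question of [1] in three respects. The proof needs $P$ to be positive semidefinite, so it does not cover the non-lazy walk. It does not give local uniqueness for $\alpha<\frac12$. Finally, for $h=0$ in low dimensions we expect $\alpha_*>\frac12$ but do not prove it. (In $\mathbb Z^3$ the density of $\mathcal V^{1/2}$ is about $0.57$.)

### 1.2. Proof outline

The central idea of [10] is that a monotone disconnection estimate, at a quasi-polynomial scale, already forces strong percolation. Large clusters then come close in many places, and in each place they can be glued at moderate cost along a bridge of boxes that shrink towards the two clusters. Loop soups suit this method. Each box of a bridge meets only a few loops large enough to reach the clusters, and sprinkling can erase these.

The method breaks down if loops of all sizes are present, because one long loop can spoil many attempts at once. We therefore remove the long loops first. For the lazy walk, the visit counts at intensity $\frac12$ are Poisson variables with random means $\varphi_x^2/2$, where $\varphi$ is Gaussian. In this description, adding long loops amounts to adding to $\varphi$ an independent field of small amplitude, and that effect is dominated by a slight sprinkling of loops of length one. Any soup with $\alpha\ge\frac12$ contains such a Gaussian layer. We can thus absorb all its long loops, except in rare independent boxes.

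It remains to prove the disconnection estimate for the truncated soups. If it failed at all large scales, the rare boxes could themselves be absorbed by sprinkling. One could then compare all truncations with a fixed one, for which the estimate holds by an adaptation of [8]. This dichotomy is modelled on the interpolation scheme of [9].

### 1.3. Organization

Section 2 collects preliminaries. Sections 3 and 4 derive a finite energy property and the domination from the Gaussian layer. Section 5 reduces Theorem 1.1 to a gluing property and two estimates for truncated soups, which are proved in Sections 6 and 7. Section 8 proves Proposition 1.2.

## 2. Preliminaries

Distances and diameters refer to the sup-norm $|\cdot|$, and $B(x,r)=x+B_r$. Paths and connectivity are nearest-neighbour, unless prefixed by $*$, which allows steps of sup-norm one. The set $\partial A$ is the inner boundary of $A$, and $\overline A$ is $A$ together with its neighbours. Constants may depend on $d$, on $h$ and on the intensities under discussion.

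Soups at different intensities are coupled by independent thinning. For fields with values in $\mathbb N\cup\{\infty\}$, we write $N\preceq N'$ if $\mathbb EF(N)\ge\mathbb EF(N')$ for all bounded, local, decreasing $F$.

The set $\mathcal V_0^\alpha$ is a Bernoulli site percolation whose parameter tends to $0$ as $\alpha\to\infty$, so $\alpha_c(0)<\infty$. Since $\alpha_c(L)$ is non-increasing, we may set
$$\alpha_\infty=\lim_{L\to\infty}\alpha_c(L)\in[\alpha_*,\infty).$$

### 2.1. Connectivity of interfaces

We use the following slightly weakened form of [10, Lemma 2.1].

**Lemma 2.1.** *Let $m>n\ge1$. Suppose that $U\cup U'=B_m\setminus B_{n-1}$ and that each of $U,U'$ contains a path from $\partial B_n$ to $\partial B_m$. Then there is a $*$-path from $\partial B_n$ to $\partial B_m$ all of whose sites are within distance $2$ of both $U$ and $U'$.*

We also use that the exterior $*$-boundary of a finite $*$-connected set is connected [7, 20].

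### 2.2. Loop soups

We use the Harris inequality, Russo's formula and the Poincaré inequality for Poisson processes [15]. Let $f$ be the indicator of a local event that decreases with the loop configuration $\omega$, and let $I(\gamma)=\mathbb P[f(\omega)=1,\ f(\omega+\delta_\gamma)=0]$. The last two state that
$$-\frac{d}{d\alpha}\mathbb Ef=\sum_\gamma\mu(\gamma)I(\gamma),\qquad
\mathbb E\,\mathrm{Var}(f\mid\text{loops rooted outside }U)\le\alpha\sum_{\gamma\text{ rooted in }U}\mu(\gamma)I(\gamma).\tag{2.1}$$
The sums run over the loops present in the model at hand. The loops visiting a given site have finite total weight. The next bound is standard, see [5].

**Lemma 2.2.** *For $s\ge1$, the loops that meet $B_s$ and leave $B_{2s}$ have total weight at most $C$.*

*Proof.* For $x,y\in B_s$, let $H(x,y)$ be the probability that the walk from $x$, after leaving $B_{2s}$, first returns to $B_s$ at $y$. Cutting loops at these returns shows that the weight equals $\sum_{k\ge1}\mathrm{tr}(H^k)/k$. The row sums of $H$ are at most $1-c$, and $H(x,y)\le CH(0,y)$ by Harnack's inequality. Hence $\mathrm{tr}(H^k)\le C(1-c)^k$. ∎

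The following argument goes back to [3, 9].

**Lemma 2.3.** *If $\alpha<\alpha_\infty$, $s\ge1$ and $|u-v|\le s$, then $\mathbb P[u\leftrightarrow v\text{ in }\mathcal V^\alpha\cap B(u,2s)]\ge cs^{-C}$.*

*Proof.* The set $\mathcal V_s^\alpha$ percolates and has range of dependence $2s$. By a Peierls argument, it connects $B_s$ to $\partial B_{3s}$ with probability at least $c(d)$. By Lemma 2.2, with probability at least $c$ and independently of $\mathcal V_s^\alpha$, no loop of diameter greater than $s$ meets $B_{3s}$. So the crossing bound also holds for $\mathcal V^\alpha$.

By union bounds and symmetry, some $y\in B_s$ with $y_1=s$ is connected to $0$ in $\mathcal V^\alpha\cap B_s$ with probability at least $cs^{-2d}$. Reflecting in the hyperplane $\{x_1=s\}$ and using Harris' inequality, $0$ is connected to $2se_1$ inside $B_s\cup B(2se_1,s)$ with probability at least $cs^{-4d}$. This holds for all $s$. We now go from $u$ to $v$ one coordinate at a time, correcting parities by unit steps. ∎

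### 2.3. The Gaussian layer

For a finite box $\Lambda$, the restriction $P_\Lambda$ of $P$ is symmetric with spectrum in $(0,1)$. For $t\in(0,1]$, let $K_t=\sum_{n\ge1}t^nP_\Lambda^n$, and let $\mu_{\Lambda,t}$ give weight $t^n\mu(\gamma)$ to each loop of length $n$ inside $\Lambda$. The next representation is classical, see [16, 19].

**Lemma 2.4.** *The visit counts of a soup with intensity $\frac12\mu_{\Lambda,t}$ have the following law. Sample a centred Gaussian vector $\varphi$ with covariance $K_t$, and then independent Poisson variables with means $\lambda_x=\varphi_x^2/2$.*

*Proof.* Let $Z$ be the diagonal matrix with entries $z_x\in[0,1]$. For the soup, the expectation of $\prod_xz_x^{N(x)}$ is
$$\Big(\frac{\det(I-tP_\Lambda)}{\det(I-tP_\Lambda Z)}\Big)^{1/2}=\det\big(I+K_t(I-Z)\big)^{-1/2}=\mathbb E\,e^{-\sum_x(1-z_x)\lambda_x}.\qquad∎$$

## 3. Finite energy

Conditioning on the visit counts outside a set could reveal that long loops pass through it. The next result shows that for $\alpha\ge\frac12$ the set can still be emptied.

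**Proposition 3.1.** *Let $\alpha\ge\frac12$, and let $N$ count the visits of the loops contained in a finite box $\Lambda$. Let $\xi$ be an independent field of i.i.d. Poisson variables with mean $\delta>0$, and let $\overline Q\subset\Lambda$. On the event that $N+\xi\le k$ on $\overline Q$,*
$$\mathbb P\big[N\equiv0\text{ on }Q\ \big|\ N+\xi,\ N|_{\Lambda\setminus Q}\big]\ge c(\alpha,\delta,k,|Q|)>0.$$

*Proof.* Write $w(\mathbf n)=\mathbb P[N=\mathbf n]$, which is positive for every $\mathbf n$. We first show that
$$(\mathbf n_x+1)\,w(\mathbf n+\delta_x)\le\alpha\Big(1+3\max_{|y-x|_1\le1}\mathbf n_y\Big)^2w(\mathbf n).\tag{3.1}$$
Keep each loop with probability $1/(2\alpha)$. The counts $N'$ of the kept loops are as in Lemma 2.4 with $t=1$, and they are independent of $N-N'$. The thinning gives the first equality below, and the conditional Poisson law gives the second:
$$\mathbb E[N(x);N=\mathbf n+\delta_x]=2\alpha\,\mathbb E[N'(x);N=\mathbf n+\delta_x]=\alpha\,\mathbb E[\varphi_x^2;N=\mathbf n].$$
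It therefore suffices to bound $u^2=\mathbb E[\varphi_x^2\mid N'=\mathbf m]$ for $\mathbf m\le\mathbf n$.

Since $K_1^{-1}+I=P_\Lambda^{-1}$, we have $u^2=\langle X_x^2W\rangle/\langle W\rangle$. Here $\langle\cdot\rangle$ is expectation for a centred Gaussian vector $X$ with covariance $P_\Lambda$, and $W=\prod_yX_y^{2\mathbf m_y}$. Gaussian integration by parts gives
$$\langle X_x^2W\rangle=\tfrac12\langle W\rangle+\sum_{y:\,\mathbf m_y\ge1}2\mathbf m_yP(x,y)\langle X_xW/X_y\rangle.$$
All covariances are nonnegative, so Wick's formula gives $\langle W\rangle\ge\frac12\langle W/X_y^2\rangle$. By the Cauchy–Schwarz inequality,
$$u^2\le\tfrac12+2\sqrt2\,u\sum_yP(x,y)\mathbf m_y,$$
and (3.1) follows.

Given $N+\xi$ and $N|_{\Lambda\setminus Q}$, there are at most $(k+1)^{|Q|}$ possible values of $N|_Q$. By repeated use of (3.1) and the explicit law of $\xi$, each of them is at most $C(\alpha,\delta,k,|Q|)$ times as likely as the zero configuration. ∎

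## 4. Absorbing the long loops

Put $\rho_L=\exp(-L^{1/20})$. Declare each box $B(z,3L)$, $z\in L\mathbb Z^d$, *bad* with probability $\rho_L$, independently of the other boxes, of other scales and of the loops. Let $\mathfrak B_L$ be the union of the bad boxes at scale $L$.

**Proposition 4.1.** *Let $\alpha\ge\frac12$ range over a bounded interval. There is $\varepsilon_L=CL^{-1/16}$ such that, for all large $L$,*
$$N_{2L}^\alpha\preceq N_L^{\alpha+\varepsilon_L}+\infty\cdot1_{\mathfrak B_L},\tag{4.1}$$
$$N^\alpha\preceq N_L^{\alpha+C\varepsilon_L}+\infty\cdot1_{\mathfrak B},\qquad\mathfrak B=\bigcup_{j\ge0}\mathfrak B_{2^jL}.\tag{4.2}$$

*Proof.* **One box.** Let $\Lambda=B(z,3L)$, $t=\exp(-L^{-1/2})$ and $\varepsilon=2L^{-1/16}$. Consider three count fields on $\Lambda$:

- $N_1$, for the intensity $\frac12\mu_{\Lambda,1}$;
- $N_t$, for the intensity $\frac12\mu_{\Lambda,t}$;
- $N_0$, for the restriction of $\frac12\mu_{\Lambda,t}$ to diameters at most $L$.

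Let $\xi$ be an independent i.i.d. Poisson field on $\Lambda$ with mean $\varepsilon$. We claim that every bounded decreasing $g\ge0$ satisfies
$$\mathbb Eg(N_1)\ge(1-\rho)\,\mathbb Eg(N_0+\xi),\qquad\rho=C\exp(-cL^{1/16}).\tag{4.3}$$

The loops counted by $N_t$ but not by $N_0$ are independent of $N_0$ and have total weight at most $|\Lambda|\sum_{n>L}t^n\le Ce^{-c\sqrt L}$. So it suffices to prove (4.3) with $N_t$ in place of $N_0$.

The matrix $K_1-K_t$ is positive semidefinite, and its diagonal entries are at most
$$C\sum_{n\ge1}\min(1,nL^{-1/2})\,n^{-3/2}\le CL^{-1/4}.$$
Take independent centred Gaussian vectors $\varphi,\psi$ with covariances $K_t$ and $K_1-K_t$, and independent unit-rate Poisson counting processes $\Pi_x$. With $\lambda_x=\varphi_x^2/2$, Lemma 2.4 lets us set
$$N_t(x)=\Pi_x(\lambda_x),\qquad\xi(x)=\Pi_x(\lambda_x+\varepsilon)-\Pi_x(\lambda_x),\qquad N_1(x)=\Pi_x\big((\varphi_x+\psi_x)^2/2\big).$$
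If $\max|\varphi|\le L^{1/32}$ and $\max|\psi|\le L^{-3/32}$, then $N_1\le N_t+\xi$. The condition on $\psi$ is independent of $(\varphi,N_t,\xi)$ and fails with probability at most $C\exp(-cL^{1/16})$.

To handle the condition on $\varphi$, let $G(\mathbf n)=\mathbb Eg(\mathbf n+\xi)$, and let $N_t^x$ be $N_t$ with its value at $x$ replaced by $0$. Write $(m)_k=m(m-1)\cdots(m-k+1)$. Then
$$\mathbb E[\lambda_x^kG(N_t)]=\mathbb E\big[(N_t(x))_k\,G(N_t-k\delta_x)\big]\le\mathbb E\big[(N_t(x))_k\,G(N_t^x)\big]\le\mathbb E[\lambda_x^k]\,\mathbb EG(N_t^x).$$
The last step is Harris' inequality for the loops. The same inequality gives
$$\mathbb EG(N_t)\ge\mathbb P[N_t(x)=0]\,\mathbb EG(N_t^x)\ge c\,\mathbb EG(N_t^x).$$
The variance of $\varphi_x$ is bounded, so summing over $k$ yields $\mathbb E[e^{c\lambda_x}G(N_t)]\le C\,\mathbb EG(N_t)$. Hence
$$\mathbb E\big[G(N_t);\ \max|\varphi|>L^{1/32}\big]\le C|\Lambda|e^{-cL^{1/16}}\,\mathbb EG(N_t),$$
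which proves (4.3).

**Removing the loops of one box.** Let $\nu$ be a loop intensity that is at least $\frac12\mu$ on the loops in $\Lambda$ of diameter at most $L$. Let $\Delta\le\frac12\mu$ be carried by the loops in $\Lambda$ of larger diameter. Denote the corresponding counts by $N_\nu$ and $N_{\nu+\Delta}$. We can write $N_\nu=N'+N_0$ with independent terms, and then $N_{\nu+\Delta}\preceq N'+N_1$.

For a bounded local decreasing $F$, condition on $N'$ and apply (4.3) to
$$g(\mathbf n)=F(N'+\mathbf n)-F(N'+\infty\cdot1_\Lambda).$$
This gives
$$N_{\nu+\Delta}\preceq N_\nu+\xi+\infty\cdot\beta\,1_\Lambda,\tag{4.4}$$
where $\beta$ is an independent Bernoulli variable with parameter $\rho$. A loop of length one has weight $\frac12$, so adding $\xi$ amounts to raising the intensity of these loops in $\Lambda$ by $2\varepsilon$.

**All boxes.** Every loop of diameter at most $2L$ lies in one of the boxes $B(z,3L)$. Split the restriction of $\alpha\mu$ to diameters in $(L,2L]$ into measures $\Delta$ as above, with at most $\lceil2\alpha\rceil$ of them per box. Remove these one at a time by (4.4). The hypothesis on $\nu$ holds throughout because $\alpha\ge\frac12$, and only finitely many steps affect a local $F$.

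Each site lies in at most $7^d$ boxes, and $\lceil2\alpha\rceil\rho\le\rho_L$ for large $L$. This proves (4.1). Iterating over the scales $2^jL$ gives (4.2), since $N^\alpha_{2^jL}$ eventually equals $N^\alpha$ on any finite set. ∎

## 5. Strong percolation from the gluing property

We use the scales
$$M=M(L)=\big\lceil\exp\{(\log L)^4\}\big\rceil,\qquad b=\lfloor M/20\rfloor,$$
and the disconnection estimate
$$\mathbb P\big[B_{3L}\not\leftrightarrow\partial B_M\text{ in }\mathcal V_L^{\alpha_1}\big]\le M^{-2d}.\tag{5.1}$$
Theorem 1.1 follows from three statements about truncated soups.

**Proposition 5.1 (Gluing).** *Let $0<\alpha'<\alpha_1<\alpha_\infty$, and let $L\to\infty$ along scales satisfying (5.1). With probability tending to one, all clusters of $\mathcal V_L^{\alpha_1}\cap B_{4b}$ meeting both $B_{3b}$ and $\partial B_{4b}$ are connected in $\mathcal V_L^{\alpha'}\cap B_{4b}$.*

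**Proposition 5.2.** *If $\frac12\le\alpha_1<\alpha_\infty$, then (5.1) holds for arbitrarily large $L$.*

**Proposition 5.3.** *If $\alpha>\alpha_c(L)$, then $\mathbb P[0\leftrightarrow\partial B_n\text{ in }\mathcal V_L^\alpha]\le e^{-c(L)n}$.*

We also need a renormalization lemma, in which $b$ may be any integer in $[L,M]$. Call the points $x\in b\mathbb Z^d$ *blocks*, and call $Q_x=x+\{0,\dots,b-1\}^d$ the *cell* of $x$. Adjacency of blocks and of cells is that of $b\mathbb Z^d$. Suppose that blocks are declared *good* according to events that are independent of $\mathfrak B$ and have range of dependence $20b$. A block $x$ is *fine* if it is good and $B(x,7b)\cap\mathfrak B=\emptyset$.

**Lemma 5.4.** *There is $\varepsilon_0(d)>0$ with the following property. Suppose that $L$ is large and each block is good with probability at least $1-\varepsilon_0$. Then, with probability at least $1-C(L)e^{-n^c}$, there is a set $\mathcal K$ of fine blocks such that:*

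*(a) the blocks of $\mathcal K$ are connected to each other by paths of fine blocks in $B_{7n/4}$;*

*(b) every connected family of cells meeting $B_n$, whose union has diameter at least $n/10$, contains at least $n^{1/4}$ cells of $\mathcal K$.*

*Proof.* By [17], we may assume that the blocks fail to be good independently, with a small probability $\varepsilon$. To each such block $x$ associate the *obstacle* $B(x,b)$. To each bad box $B(z,3L_j)$, where $L_j=2^jL$, associate the obstacle $B(z,3L_j+8b)$. A $*$-path of non-fine blocks is covered by a chain of distinct obstacles, each meeting the next.

Give an obstacle of radius $R$ the weight $(R/b)^d$. The expected total weight of the obstacles meeting a given box of radius $R\ge b$ is at most
$$(R/b)^d\Big(C\varepsilon+C\sum_{j\ge0}\rho_{L_j}(L_j+b)^{2d}\Big)\le\tfrac12(R/b)^d,$$
provided $\varepsilon$ is small and $L$ is large. So the expected number of chains of $k$ obstacles starting at a given block is at most $2^{-k}$. Also, with probability at least $1-Ce^{-n^c}$, no obstacle of radius greater than $n^{1/4}$ meets $B_{2n}$. Hence, with probability at least $1-Ce^{-n^c}$, all $*$-clusters of non-fine blocks in $B_{2n}$ have diameter at most $\sqrt n$.

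Fill in the holes of these clusters, and let $\mathcal K$ consist of the blocks in $B_{3n/2}$ that lie in no filled cluster. Then (a) holds because exterior $*$-boundaries are connected, so paths can be diverted around each cluster. Two filled clusters are either nested, or disjoint and non-adjacent. Every path of blocks in $B_{3n/2}$ with diameter greater than $\sqrt n$ therefore meets $\mathcal K$, which gives (b) for large $n$. ∎

**Proof of Theorem 1.1.** We show that the estimate in ii) holds for every $\alpha\in[\frac12,\alpha_\infty)$. Choose $\alpha<\alpha_2<\alpha'<\alpha_1<\alpha_\infty$. Call a block $x$ good if the following three conditions hold.

1. There is a path $\Gamma_x$ in $\mathcal V_L^{\alpha_1}\cap B(x,7b)$ from $Q_x$ to $\partial B(x,7b)$.
2. The translate by $x$ of the event in Proposition 5.1 occurs.
3. $N_L^{\alpha_1}\le k$ on $B(x,2b)$.

By Propositions 5.1 and 5.2, we can fix $L$, and then $k$, so that Lemma 5.4 applies and $\alpha_2+C\varepsilon_L\le\alpha'$ in (4.2).

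Let $x,x'$ be adjacent fine blocks. Both $\Gamma_x$ and $\Gamma_{x'}$ cross from $B(x,3b)$ to $\partial B(x,4b)$, so by condition 2 they are connected in $\mathcal V_L^{\alpha'}\setminus\mathfrak B$. Consequently, the field $\widetilde N=N_L^{\alpha'}+\infty\cdot1_{\mathfrak B}$ has the following property with probability at least $1-Ce^{-n^c}$.

> $(\mathcal A_n)$ There is a connected set $\Gamma\subset\{\widetilde N\le h\}\cap B_{2n}$ such that every family of cells as in (b) contains at least $n^{1/4}$ cells $Q$ that meet $\Gamma$ and satisfy $\widetilde N\le k$ on $\overline Q$.

This event is local and decreasing in $\widetilde N$.

Now let $N$ count the visits of the loops at intensity $\alpha$ that are contained in a box $\Lambda\supset B_{3n}$. Let $\xi$ be an independent i.i.d. Poisson field with mean $(\alpha_2-\alpha)/2$. Then $N+\xi\preceq N^{\alpha_2}$. By (4.2), the bound on the probability of $(\mathcal A_n)$ also holds for $\widetilde N=N+\xi$.

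Condition on $N+\xi$, assume $(\mathcal A_n)$, and fix a corresponding $\Gamma$. Call the cells with the two properties in $(\mathcal A_n)$ *useful*. Applying $(\mathcal A_n)$ to a row of cells in $B_{n/4}$ and to one in $B_n\setminus B_{3n/4}$ shows that $\mathrm{Exist}(n)$ holds for the set $\{N\le h\}$.

For uniqueness we use an exploration similar to one in [14]. Fix $x\in B_n$ and explore its cluster in $\{N\le h\}\cap B_n$, revealing $N$ one cell at a time. Start with the cell of $x$. Afterwards, reveal a cell only if it contains a site of $B_n$ neighbouring the part of the cluster found so far.

By Proposition 3.1, each time a useful cell is revealed, $N$ vanishes on it with conditional probability at least $c$. In that case $x$ is connected to $\Gamma$ in $\{N\le h\}\cap B_{2n}$. If the cluster has diameter at least $n/10$, then at least $n^{1/4}$ useful cells are revealed. So the conditional probability that the cluster is this large but not connected to $\Gamma$ is at most $(1-c)^{n^{1/4}}$. A union bound over $x$, followed by the limit $\Lambda\uparrow\mathbb Z^d$, proves the estimate.

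Since $\alpha_*\le\alpha_\infty$, this gives ii). The events $\mathrm{Exist}(2^j)\cap\mathrm{Unique}(2^j)$, for all large $j$, produce an infinite cluster. Hence $\mathcal V^\alpha$ percolates for all $\alpha\in[\frac12,\alpha_\infty)$, and therefore
$$\alpha_*\le\alpha_\infty\le\max(\alpha_*,\tfrac12).$$
This proves the last assertion of the theorem. If $\alpha>\max(\alpha_*,\frac12)$, then $\alpha>\alpha_c(L)$ for some $L$, and i) follows from Proposition 5.3 and the inclusion $\mathcal V^\alpha\subset\mathcal V_L^\alpha$. ∎

## 6. Gluing clusters

We prove Proposition 5.1. The plan is that of [10], and the reduction of the number of clusters annulus by annulus originates in [2].

Let $B=B_{4b}$, and let $S$ be the union of the clusters of $\mathcal V_L^{\alpha_1}\cap B$ that meet $\partial B$. Call a loop *revealed* if it meets $\overline S\cup\partial B$, and let $\mathcal G$ be generated by $S$ and the revealed loops. The event $\{S=A\}$ depends only on the loops meeting $\overline A\cup\partial B$. So, given $\mathcal G$, the unrevealed loops form a Poisson process with intensity at most $\alpha_1\mu$. We obtain $\mathcal V_L^{\alpha'}$ by erasing each loop independently with probability $\delta=1-\alpha'/\alpha_1$.

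### 6.1. Bridges

For $u\in\mathbb Z^d$ and $s\ge2$, let $X(u,s)$ be the number of loops that meet $B(u,2s)$ and leave $B(u,4s)$. Let $X(u,1)$ be the number of all loops meeting $B(u,2)$. These are Poisson variables with bounded means, by Lemma 2.2.

Call $z\in\mathbb Z^d$ *tame* if $X(u,s)\le(\log L)^2$ for all $u\in B(Lz,31L)$ and $s\le L$. Call it *weakly tame* if this holds when only revealed loops are counted. Tameness depends only on the loops rooted in $B(Lz,35L)$, and its probability tends to one. Weak tameness is $\mathcal G$-measurable and follows from tameness.

**Lemma 6.1.** *Condition on $\mathcal G$ and on a partition $S=S_1\sqcup S_2$. Suppose that $z$ is weakly tame, that $B(Lz,50L)\subset B$, and that both $S_1$ and $S_2$ meet $B(Lz,5L)$. Then there is an event of conditional probability at least $\exp\{-C(\log L)^3\}$ on which $S_1$ and $S_2$ are connected in $\mathcal V_L^{\alpha'}\cap B(Lz,33L)$. It depends only on the loops meeting this box and on which of them are erased.*

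*Proof.* Choose $x\in S_1$ and $y\in S_2$ to minimize
$$|x-y|+\tfrac12|x-Lz|+\tfrac12|y-Lz|.$$
The minimum is at most $15L$. Thus $x,y\in B(Lz,30L)$ and $D=|x-y|\le15L$.

Let $p_t=x+t(y-x)/D$ for $t\in[0,D]$. If $x'\in S_1$ and $|x'-p_t|=a$, comparing the pairs $(x',y)$ and $(x,y)$ gives
$$a+(D-t)+\tfrac12(t+a)\ge D,$$
that is, $a\ge t/3$. The same argument applies to $S_2$, so
$$\mathrm{dist}(p_t,S)\ge\tfrac13\min(t,D-t).\tag{6.1}$$

Starting from $t_0=0$, define
$$s_j=\max\big(1,\lfloor\min(t_j,D-t_j)/40\rfloor\big),\qquad t_{j+1}=t_j+s_j,\qquad u_j=\lfloor p_{t_j}\rfloor,$$
where the last integer part is taken coordinatewise. After $J\le C\log L$ steps we reach $u_J=y$, and $|u_{j+1}-u_j|\le s_j$ for all $j$. The boxes $B(u_j,2s_j)$, $j<J$, form the bridge.

If $s_j\ge2$, then $\mathrm{dist}(u_j,S)\ge10s_j$ by (6.1). Every revealed loop meeting $B(u_j,2s_j)$ is therefore counted in $X(u_j,s_j)$. This is also true when $s_j=1$. So at most $J(\log L)^2$ revealed loops meet the bridge, and all of them are erased with probability at least $\delta^{J(\log L)^2}$.

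Independently of this, consider the sites visited at most $h$ times by unrevealed loops. By Lemma 2.3 and Harris' inequality, with probability at least $(cL^{-C})^J$ these sites connect $u_j$ to $u_{j+1}$ inside $B(u_j,2s_j)$ for every $j<J$. When both events occur, $x$ and $y$ are connected in $\mathcal V_L^{\alpha'}$. ∎

### 6.2. Merging

Set
$$I=\lceil\log_2|B|\rceil,\qquad w=\lfloor b/I\rfloor,\qquad m_i=4b-iw,\qquad K=\lfloor w/(3L)\rfloor.$$
Then $m_I\ge3b$, and $K\ge\exp\{\frac12(\log L)^4\}$ for large $L$. For $0\le i<I$, define the coarse annulus
$$A_i=\{z:\ m_{i+1}+w/4\le L|z|\le m_i-w/4\}.$$
Let $\mathcal H\in\mathcal G$ be the event that both of the following hold.

- For every $z\in\bigcup_iA_i$, the box $B(Lz,3L)$ meets $S$.
- Every self-avoiding $*$-path of $K$ sites starting in $B$ contains at least $K/2$ weakly tame sites.

The first condition fails with probability at most $|B|M^{-2d}$, by (5.1) and since $M\ge20b$. The second fails with probability at most $|B|e^{-K}$, by a Peierls bound for the finitely dependent field of tame sites. So $\mathbb P[\mathcal H]\to1$, and from now on we work on $\mathcal H$.

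At stage $i$, group the clusters making up $S$ into *classes*. Two clusters are in the same class if they are connected in
$$S\cup\big(\mathcal V_L^{\alpha'}\cap(B\setminus B_{m_i})\big).$$
Let $n_i$ be the number of stage-$i$ classes that meet $B_{m_i}$. Call a stage-$i$ class *crossing* if it meets $B_{m_{i+1}}$. We claim that
$$\mathbb P\big[n_{i+1}>\max(1,n_i/2)\ \big|\ \mathcal G\big]\le|B|\exp\big\{-cKe^{-C(\log L)^3}\big\}.\tag{6.2}$$

Condition also on the loops meeting $B\setminus B_{m_i}$ and on which of them are erased. This fixes the classes. If at most one class is crossing, then $n_{i+1}\le1$.

Otherwise, let $S_1$ be a crossing class and $S_2=S\setminus S_1$. The two sets
$$\{z\in A_i:\ B(Lz,3L)\cap S_j\ne\emptyset\},\qquad j=1,2,$$
cover $A_i$, and each of them crosses it. Lemma 2.1 gives a self-avoiding $*$-path of $K$ sites $z$ for which both $S_1$ and $S_2$ meet $B(Lz,5L)$. On $\mathcal H$, this path contains $cK$ weakly tame sites at mutual distance greater than $100$.

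The corresponding events of Lemma 6.1 involve disjoint families of loops, none of which meets $B\setminus B_{m_i}$. They are thus independent and unaffected by the extra conditioning. Outside an event whose probability is bounded by the right-hand side of (6.2), every crossing class is therefore joined inside $B_{m_i}\setminus B_{m_{i+1}}$ to another class counted by $n_i$. Each class counted by $n_{i+1}$ then contains at least two classes counted by $n_i$. This proves (6.2).

The right-hand side of (6.2), multiplied by $I$, tends to zero. Since $n_0\le|B|\le2^I$, we have $n_I\le1$ with probability tending to one. As $m_I\ge3b$ and $S\subset\mathcal V_L^{\alpha'}$, Proposition 5.1 follows. ∎

## 7. Estimates for truncated soups

In §7.1 and §7.2 the truncation $L\ge1$ is fixed, and constants may depend on it.

### 7.1. Proof of Proposition 5.3

We follow [12]. Let $\theta_n=\mathbb P[0\leftrightarrow\partial B_n\text{ in }\mathcal V_L^\alpha]$ for $n\ge1$, and $\theta_0=1$. Group the loops by their root to obtain independent coordinates.

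Choose $k$ uniformly in $\{1,\dots,n\}$ and explore the clusters of $\partial B_k$ in $B_n$. This determines whether $0\leftrightarrow\partial B_n$, and it queries any given coordinate with probability at most $\frac Cn\sum_{j<n}\theta_j$.

The OSSS inequality [18] bounds the variance $\theta_n(1-\theta_n)$ by the sum, over coordinates, of the query probability times the probability that resampling the coordinate changes the outcome. Together with (2.1), it gives
$$-\theta_n'\ge c\,\frac{n\theta_n}{\sum_{j<n}\theta_j}$$
on compact intervals of positive intensities. By [12, Lemma 3.1], this inequality yields a threshold with $\lim_n\theta_n>0$ below it and exponential decay above it. The threshold must be $\alpha_c(L)$. ∎

### 7.2. Disconnection at a fixed truncation

**Proposition 7.1.** *If $0<\alpha<\alpha_c(L)$, then $\mathbb P[B_r\not\leftrightarrow\partial B_R\text{ in }\mathcal V_L^\alpha]\le e^{-cr^{d-1}}$ for all large $r$ and all $R\ge2r$.*

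We adapt the argument given in [8] for Bernoulli percolation. The changes needed for finite-range dependence are the buffer zones and the patches below.

*Proof.* **Patches.** A family of *patches* of radius $a$ and density $\eta$ consists of the boxes $B(x,a)$ centred at the sites of a Bernoulli percolation with parameter $\eta$. We claim that for $\alpha<\alpha'$ and any $a$, there is $\eta>0$ such that $\mathcal V_L^\alpha$ stochastically dominates the union of $\mathcal V_L^{\alpha'}$ with independent patches.

The number of loops rooted at a site is Poisson, and their shapes are i.i.d. For Poisson variables $Y,Y'$ with $\mathbb EY<\mathbb EY'$, the ratio $\mathbb P[Y\ge j]/\mathbb P[Y'\ge j]$ is non-increasing in $j$ and is less than $1$ at $j=1$. So the soup at intensity $\alpha$ is dominated by the soup at intensity $\alpha'$ in which, independently at each site, all loops rooted there are erased with some probability $\eta_0>0$.

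For $|x-y|\le a+L$, let $\beta_{x,y}$ be independent Bernoulli variables with parameter $\eta_0/|B_{a+L}|$. Erase the loops rooted at $y$ if $\beta_{x,y}=1$ for some $x$, which has probability at most $\eta_0$. The box $B(x,a)$ is then open whenever $\beta_{x,y}=1$ for all $y$. This proves the claim.

Fix $\alpha'\in(\alpha,\alpha_c(L))$ and $a=2L+1$, and let $W=\mathcal V_L^{\alpha'}$. Applying the claim three times, $\mathcal V_L^\alpha$ dominates $W\cup Z_0\cup Z_1\cup Z_2$. Here $Z_0,Z_1,Z_2$ are independent families of patches with a common density $\eta>0$ and radii $0$, $a$ and $2a+3$.

Working inside $B_R$, let $\mathsf K$ be the cluster of $\partial B_R$ in $W\cup Z_0\cup Z_1\cup\partial B_R$. Let $\mathsf C$ be the cluster of $B_r$ in $W\cup Z_0\cup Z_1\cup Z_2\cup\partial B_R\cup B_r$. It suffices to bound the probability of $\mathcal D=\{\mathsf C\cap\partial B_R=\emptyset\}$, since the complement of $\mathcal D$ gives a crossing from $B_{r+1}$ to $\partial B_{R-1}$.

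A *touch* is a site of $\mathsf K$ within distance $2a+3$ of $\mathsf C$. Let $T$ be the number of touches, and let $t=\lfloor c_1r^{d-1}\rfloor$ with $c_1$ small. We prove
$$\mathbb P[\mathcal D,\ T\ge t]\le(1-\eta)^t,\qquad\mathbb P[T\ge t\mid\mathcal D]\ge(1-\eta/2)^t,\tag{7.1}$$
which together imply the proposition.

**The upper bound.** Condition on $W,Z_0,Z_1$ and grow $\mathsf C$ from $B_r$. Examine a potential patch of $Z_2$ as soon as it meets or neighbours the current cluster. Every patch centred at a touch is examined. On $\mathcal D$, each examined patch centred in $\mathsf K$ is absent. This gives the first bound in (7.1).

**The lower bound.** Condition on $\mathsf C=A$, where $A\cap\partial B_R=\emptyset$. The following remain unconditioned: the loops rooted at distance more than $L+1$ from $A$, the set $Z_0$ at distance more than $1$, and the centres of $Z_1$ at distance more than $a+1$. Let $A^+$ be the set of sites within distance $a+2$ of $A$.

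We grow a set $K\subset\mathsf K$, starting from $\partial B_R$, and gain at least one touch per successful step. At each step, let $F$ be the set of sites within distance $a$ of $K$, and let $O=B_R\setminus(A^+\cup F)$. The loops examined so far will all be rooted within distance $L+1$ of $K$. Hence, given the past, $W\cap O$ has its unconditioned law.

For a connected set $\sigma\subset O$, let $\mathcal C(\sigma)$ be the union of $\sigma$ and the clusters of $W\cap O$ that meet or neighbour $\sigma$. Define two increasing events, whose probabilities we compute under the unconditioned law of $W$:
$$\begin{aligned}
\mathsf I(\sigma)&=\{\sigma\text{ has a neighbour in }F,\text{ or }\mathcal C(\sigma)\text{ has a neighbour in }F\cap W\},\\
\mathsf J(\sigma)&=\{\mathcal C(\sigma)\text{ has a neighbour in }A^+\}.
\end{aligned}$$
Given $\varepsilon>0$, choose $m$ so that an $\ell^1$-ball of radius $m$ meets an infinite cluster of $W$ with probability at least $1-\varepsilon^2$.

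Let $\sigma$ be a ball of radius $m$ for the graph distance in $O$. Either $\sigma$ has a neighbour outside $O$, so that $\mathsf I(\sigma)$ or $\mathsf J(\sigma)$ is certain, or $\sigma$ is a full $\ell^1$-ball. In both cases $\mathbb P[\mathsf I(\sigma)\cup\mathsf J(\sigma)]\ge1-\varepsilon^2$. By Harris' inequality, one of the two events has probability at least $1-\varepsilon$.

Follow a ray from $B_r$ in direction $e_1$ that stays at distance more than $a$ from the touches in $K$. Its first site in $F$ neither belongs to $A^+$ nor neighbours it, as otherwise there would be a touch within distance $a$ of the ray. So the ray contains a segment in $O$ whose first site neighbours $A^+$ and whose last site neighbours $F$. For the ball centred at the first site $\mathsf J$ is certain, and for the last $\mathsf I$ is certain. Comparing consecutive balls, we find a ball $\sigma$ of radius $m+1$ in $O$, centred on the ray, with
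$$\mathbb P[\mathsf I(\sigma)]\ge1-\varepsilon,\qquad\mathbb P[\mathsf J(\sigma)]\ge1-\varepsilon.\tag{7.2}$$

Let $\sigma^+$ be the set of sites of $B_R$ within distance $a+1$ of $\sigma$. It is connected and at distance at least $2$ from $A$. Call $\sigma$ a *seed* if $\sigma^+\subset Z_0$.

At each step we test $\ell$ such balls, with disjoint sets $\sigma^+$ that avoid all previously tested sites. This is possible as long as we have made fewer than $t$ steps and found fewer than $t$ touches. Indeed, there are $(2r+1)^{d-1}$ disjoint rays, at most $C(m,\ell)\,t$ of them are excluded, and $c_1$ can be chosen after $m$ and $\ell$. For $\ell$ large, we find a seed with probability at least $1-\eta/8$.

Explore $\mathcal C(\sigma)$ for the first seed $\sigma$. If $\sigma$ neighbours $F$, then $\sigma^+$ meets $K$, so $\mathcal C(\sigma)\subset\mathsf K$.

Otherwise, let $Y$ be the number of sites of $F$ neighbouring $\mathcal C(\sigma)$. A loop of length $h+1$ that stays at a site closes that site and affects no other. Such loops are present independently at each site, with some probability $\kappa>0$. Thus (7.2) gives
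$$\kappa^j\,\mathbb P[Y\le j]\le\mathbb P[\mathsf I(\sigma)^c]\le\varepsilon.$$
Examine the centres of $Z_1$ at these $Y$ sites. They are at distance at least $a+2$ from $A$. They have not been examined before, because the sites examined earlier neighbour $K$ and so do not neighbour $O$. Any patch found joins $\mathcal C(\sigma)$ to $K$. Hence $\mathcal C(\sigma)\subset\mathsf K$ except with probability at most $\varepsilon\kappa^{-j}+(1-\eta)^j$.

If moreover $\mathsf J(\sigma)$ occurs, then $\mathcal C(\sigma)$ contains a new touch. We add $\mathcal C(\sigma)$ to $K$ and continue. Choosing $j$ large and then $\varepsilon$ small, each step succeeds with conditional probability at least $1-\eta/2$. This proves the second bound in (7.1). ∎

### 7.3. Proof of Proposition 5.2

Fix $\alpha_2\in(\alpha_1,\alpha_\infty)$, and suppose that (5.1) fails for all large $L$. Let $E=\{B_r\leftrightarrow\partial B_R\}$. We claim that for all large $L$ and all $\alpha\in[\alpha_1,\alpha_2]$,
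$$\mathbb P[E\text{ in }\mathcal V_{2L}^\alpha]\ge\mathbb P[E\text{ in }\mathcal V_L^{\alpha+2\varepsilon_L}]\qquad\text{whenever }R-r>2M(L).\tag{7.3}$$

Remove from $\mathcal V_L^\alpha$ each box $B(z,3L)$, $z\in L\mathbb Z^d$, independently with probability $1-e^{-t}$. Let $f$ be the indicator of $E$ in the resulting set, and let $\Phi(\alpha,t)=\mathbb Ef$. Let $f_z$ be the value of $f$ when $B(z,3L)$ is removed as well. Then
$$-\partial_t\Phi=\sum_z\mathbb P[f=1,\ f_z=0].$$

Fix $z$. Condition on the removed boxes and on the loops rooted outside $B(z,M+L)$, and let $p$ be the conditional probability that $f=1$. The event
$$D_z=\{B(z,3L)\not\leftrightarrow\partial B(z,M)\text{ in }\mathcal V_L^\alpha\}$$
is independent of this conditioning. For $\alpha\ge\alpha_1$ it has probability at least $M^{-2d}$, by our assumption.

Since $R-r>2M$, we have $f=f_z$ on $D_z$. Both $D_z$ and $\{f_z=0\}$ increase with the loops. By Harris' inequality, the conditional probability that $f_z=0$ is at most $M^{2d}(1-p)$. The conditional probability of $\{f=1,f_z=0\}$ is therefore at most
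$$\min\big(p,\,M^{2d}(1-p)\big)\le2M^{2d}\,p(1-p).$$

Now apply (2.1) and sum over $z$. Each root lies in at most $CM^d$ of the boxes $B(z,M+L)$, so
$$-\partial_t\Phi\le CM^{3d}\,(-\partial_\alpha\Phi)\qquad\text{for }\alpha\in[\alpha_1,\alpha_2+1].$$
Integrating along a line gives $\Phi(\alpha,t)\ge\Phi(\alpha+CM^{3d}t,0)$, as long as both intensities lie in this interval. Take $t$ with $1-e^{-t}=\rho_L$. Then $CM^{3d}t\le\varepsilon_L$ for large $L$, and (4.1) gives (7.3).

Fix $L_0$ so large that (7.3) holds for all $L\ge L_0$ and $\sum_{i\ge0}2\varepsilon_{2^iL_0}\le\alpha_2-\alpha_1$. For $L=2^jL_0$, take $r=3L$ and $R=M(L)$. Then $R-r>2M(L')$ for all $L_0\le L'\le L/2$, so we may apply (7.3) $j$ times. Since $\alpha_2<\alpha_c(L_0)$, Proposition 7.1 yields
$$M(L)^{-2d}\le\mathbb P[E^c\text{ in }\mathcal V_L^{\alpha_1}]\le\mathbb P[E^c\text{ in }\mathcal V_{L_0}^{\alpha_2}]\le e^{-c(L_0)L^{d-1}}.$$
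This is false for large $j$, which proves Proposition 5.2. ∎

## 8. Proof of Proposition 1.2

**Large $h$.** Proposition 4.1 and Lemma 5.4 do not involve $h$. Fix $L$ so large that they apply and that $C\varepsilon_L\le\frac12$ in (4.2). Take $b=L$, and call a block $x$ good if $N_L^2\le h$ on $B(x,7b)$. For large $h$, this has probability at least $1-\varepsilon_0$. The argument of Section 5, with $\alpha=1$, $\alpha_2=\frac32$, $\alpha'=2$ and $k=h$, then shows that $\mathcal V^1$ percolates.

**Large $d$.** It suffices to treat $h=0$. We show that $\mathcal V^{3/4}$ percolates by a second moment argument on oriented paths, as in [6]. Constants in this part do not depend on $d\ge8$.

Let $\alpha=\frac34$, and let $\pi,\pi'$ be independent walks from $0$ with steps uniform in $\{e_1,\dots,e_d\}$. Define
$$Z_n=E_\pi\left[\frac{1\{\pi[0,n]\subset\mathcal V^\alpha\}}{\mathbb P[\pi[0,n]\subset\mathcal V^\alpha]}\right].$$
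Then $\mathbb EZ_n=1$ and $\mathbb EZ_n^2\le Ee^{\alpha m}$, where $m$ is the total weight of the loops meeting both $\pi$ and $\pi'$. It suffices to show that $Ee^{\alpha m}<\infty$.

Let $G_d$ be the Green function of simple random walk at the origin, and let $g(x)$ be the probability that this walk hits $x$. The loops through one site have weight $\log(2G_d)$. The loops through two distinct sites $x,y$ have weight $-\log(1-g(x-y)^2)\le Cg(x-y)^2$.

The return probability after $2j$ steps is the average of $(d^{-1}\sum_i\cos\theta_i)^{2j}$ over $\theta\in[-\pi,\pi]^d$. By Jensen's inequality it is non-increasing in $d$, and for $j\ge1$ it tends to $0$ as $d\to\infty$. It also bounds all transition probabilities at times $2j$ and $2j+1$. Comparing with $d=8$, we see that $G_d\to1$ and that
$$T_d(j)=\max_{|x|_1\ge j}g(x)$$
satisfies $T_d(j)\le Cj^{-3}$ and $T_d(j)\to0$ as $d\to\infty$, for each $j\ge1$.

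Let $D_t=\pi_t-\pi'_t$. Assign each loop meeting both paths to the least $t$ for which it contains $\pi_t$ or $\pi_t'$. For $u\ge0$ we have $|\pi'_{t+u}-\pi_t|_1\ge\max(u,|D_t|_1/2)$, and the same holds with the roles of the paths exchanged. Hence
$$m\le\sum_{t\ge0}a_d(|D_t|_1),$$
where
$$a_d(0)=\log(2G_d),\qquad a_d(k)=C\sum_{u\ge0}T_d\big(\max(u,k/2)\big)^2\quad(k\ge2).$$
Odd values of $k$ do not occur. For $k\ge2$, we have $a_d(k)\le Ck^{-5}$ and $a_d(k)\to0$ as $d\to\infty$.

Split the coordinates into four groups of size at least $d/8$, and sum the coordinates within each group. This projects $D$ onto a uniformly elliptic three-dimensional walk. So, from any starting point, the expected number of times $t$ with $|D_t|_1\le k$ is at most $Ck^3$ for $k\ge2$. Moreover, starting from $0$, we have $P[D_t=0]\le\min(1/d,\,Ct^{-3/2})$ for $t\ge1$, so the expected number of visits to $0$ tends to $1$ as $d\to\infty$.

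Put $\beta(x)=\exp\{\alpha\,a_d(|x|_1)\}-1$. By dominated convergence,
$$\kappa_d=\sup_xE_x\sum_{t\ge0}\beta(D_t)\longrightarrow2^{3/4}-1<1\qquad\text{as }d\to\infty.$$
Expanding the product and using the Markov property, we obtain for large $d$
$$Ee^{\alpha m}\le E\prod_{t\ge0}\big(1+\beta(D_t)\big)\le\sum_{k\ge0}\kappa_d^k<\infty.$$
Thus $\inf_n\mathbb P[Z_n>0]>0$, and $\mathcal V^{3/4}$ percolates. ∎

## References

1. C. Alves and A. Sapozhnikov. Decoupling inequalities and supercritical percolation for the vacant set of random walk loop soup. *Electron. J. Probab.* 24, 2019.
2. I. Benjamini and V. Tassion. Homogenization via sprinkling. *Ann. Inst. Henri Poincaré Probab. Stat.* 53, 2017.
3. R. Cerf. A lower bound on the two-arms exponent for critical percolation on the lattice. *Ann. Probab.* 43, 2015.
4. Y. Chang. Supercritical loop percolation on $\mathbb Z^d$ for $d\ge3$. *Stochastic Process. Appl.* 127, 2017.
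5. Y. Chang and A. Sapozhnikov. Phase transition in loop percolation. *Probab. Theory Related Fields* 164, 2016.
6. J. T. Cox and R. Durrett. Oriented percolation in dimensions $d\ge4$: bounds and asymptotic formulas. *Math. Proc. Cambridge Philos. Soc.* 93, 1983.
7. J.-D. Deuschel and A. Pisztora. Surface order large deviations for high-density percolation. *Probab. Theory Related Fields* 104, 1996.
8. S. Diskin, P. Easo, R. Ramanan Radhakrishnan, B. Sudakov and V. Tassion. Supercritical sharpness of percolation. arXiv:2603.03257.
9. H. Duminil-Copin, S. Goswami, P.-F. Rodriguez and F. Severo. Equality of critical parameters for percolation of Gaussian free field level sets. *Duke Math. J.* 172, 2023.
10. H. Duminil-Copin, S. Goswami, P.-F. Rodriguez, F. Severo and A. Teixeira. A characterization of strong percolation via disconnection. arXiv:2308.07920.
11. H. Duminil-Copin, S. Goswami, P.-F. Rodriguez, F. Severo and A. Teixeira. Phase transition for the vacant set of random walk and random interlacements. Preprint, 2023.
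12. H. Duminil-Copin, A. Raoufi and V. Tassion. Sharp phase transition for the random-cluster and Potts models via decision trees. *Ann. of Math.* 189, 2019.
13. Y. Gao. On loop-soup clusters in three dimensions and higher. arXiv:2610.38510.
14. S. Goswami, P.-F. Rodriguez and F. Severo. On the radius of Gaussian free field excursion clusters. *Ann. Probab.* 50, 2022.
15. G. Last and M. Penrose. *Lectures on the Poisson Process.* Cambridge University Press, 2017.
16. Y. Le Jan. *Markov Paths, Loops and Fields.* Lecture Notes in Math. 2026, Springer, 2011.
17. T. M. Liggett, R. H. Schonmann and A. M. Stacey. Domination by product measures. *Ann. Probab.* 25, 1997.
18. R. O'Donnell, M. Saks, O. Schramm and R. Servedio. Every decision tree has an influential variable. *FOCS*, 2005.
19. T. Shirai and Y. Takahashi. Random point fields associated with certain Fredholm determinants I. *J. Funct. Anal.* 205, 2003.
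20. Á. Timár. Boundary-connectivity via graph theory. *Proc. Amer. Math. Soc.* 141, 2013.
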